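# Semiconcavity of the melting time and the singular set in the Stefan problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorems of Figalli, Ros-Oton and Serra on the singular set in the one-phase Stefan problem. Starting from the classical theory of the problem, it uses only linear parabolic estimates, two compactness arguments, and the theorems of Whitney and Sard. The main observation is that the melting time is semiconcave. The proof also gives Colombo's rectifiability of the exceptional set and his generic regularity theorem in $\mathbb R^4$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open, and let $u$ be a bounded solution in $\Omega\times(0,T)$ of
$$\Delta u-\partial_tu=\chi_{\{u>0\}},\qquad u\ge0,\qquad \partial_tu\ge 0,\qquad \partial_tu>0\ \text{ in }\{u>0\}.\tag{1}$$
Let $\Sigma$ be the set of singular points of the free boundary $\partial\{u>0\}$, and let $\pi_t(x,t)=t$.

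Call a subset of $\mathbb R^{n+1}$ *$m$-rectifiable* if it is a countable union of images of subsets of $\mathbb R^m$ under maps that are Lipschitz for the parabolic distance $(|x-y|^2+|t-s|)^{1/2}$. Such a set has parabolic Hausdorff dimension $\dim_{\rm par}\le m$.

**Theorem.**

1. *$\Sigma$ is $(n-1)$-rectifiable. In particular, $\dim_{\rm par}\Sigma\le n-1$.*
2. *There is a set $\Sigma^\infty\subset\Sigma$, covered by countably many $(n-1)$-dimensional $C^\infty$ submanifolds of $\mathbb R^{n+1}$, such that $\dim_{\mathcal H}\pi_t(\Sigma^\infty)=0$ and $\Sigma\setminus\Sigma^\infty$ is $(n-2)$-rectifiable (empty if $n=1$). In particular, $\dim_{\rm par}(\Sigma\setminus\Sigma^\infty)\le n-2$.*
3. *The set of singular times $\pi_t(\Sigma)$ has Hausdorff dimension $0$ if $n\le2$, Hausdorff dimension at most $1/2$ if $n=3$, and Lebesgue measure zero if $n=4$.*

### Previous results

Regular points were treated by Caffarelli [C1] and Kinderlehrer–Nirenberg [KN]. Caffarelli [C2] showed that the free boundary is a Lipschitz graph $t=\tau(x)$. Blanchet [Bl] and Lindgren–Monneau [LM] proved uniqueness of blow-ups at singular points.

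The dimension bounds and the smooth covering in the Theorem are the main results of Figalli, Ros-Oton and Serra [FRS, Theorems 1.1–1.3, Corollary 1.4]. Their proof uses Weiss and Almgren formulas and two further monotonicity formulas. It also needs homogeneous solutions of the parabolic Signorini problem, three dimension reductions, and an iteration with polynomial Ansätze of every order.

Colombo [Co], building on [FRS], simplified the hardest step by means of a frequency gap and an epiperimetric inequality. He obtained the rectifiability in (2) and the case $n=4$. He also proved a smooth expansion at every point of the top stratum and a covering by a single manifold. We do not reprove these last two refinements. For general obstacles see [D], and for the thin Stefan problem see [CCT].

### What is new

The Theorem is known, and our contribution is the proof. It uses none of the tools listed in the last two paragraphs and no result of [FRS] or [Co]. Three arguments replace them.

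- **Semiconcavity (§3–4).** The full space-time Hessian of $u$ is bounded below by $-C\partial_tu$, and so $\tau$ is semiconcave. Part (1) follows at once.
- **A second-derivative test (§5–6).** The function $\tau$ cannot be strictly concave along a curve through two singular points. Outside an $(n-2)$-rectifiable set, this gives an expansion of $u$ with error $O(r^{7/2})$.
- **Telescoping (§7).** At such a point, each face of the ice agrees at each scale with a regular free boundary, except during a very short time. Consecutive ones are exponentially close, and summing their differences gives expansions of all orders.

Several ideas are borrowed and reproved here. Lemma 1 is Caffarelli's nondegeneracy argument. Proposition 3(b) strengthens [FRS, Propositions 3.4 and 3.7], where the local maximum principle is also applied to difference quotients. Lemma 6 follows [FS] and [FRS], and the barrier in Proposition 9 is related to [FRS, Lemma 10.2].

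The plan of splitting $u$ into two solutions after an expansion of order greater than $3$, and then applying Whitney's theorem, comes from [FRS]. Savin and Yu [SY] used improvement of convexity in place of monotonicity formulas in an elliptic problem. The use of Sard's theorem in the last step also appears in [CCT].

## 2. Preliminaries

Write $H=\Delta-\partial_t$, $D=(\nabla,\partial_t)$, $x=(x',x_n)$ and $K=\{u=0\}$. Set
$$Q_r=B_r\times(-r^2,0],\qquad Q_r^*=B_r\times(-r^2,r^2),$$
$$u_r(x,t)=r^{-2}u(rx,r^2t),\qquad p_\nu(x)=\tfrac12(x\cdot\nu)^2\quad(|\nu|=1).$$
Given a sequence $r_k$, we write $u_k=u_{r_k}$. We use three classical facts.

**(F1)** [C1, CF] The solution $u$ is $C^1$ in $(x,t)$, so $Du=0$ on $K$. The derivatives $\nabla^2u$ and $\partial_tu$ are bounded in terms of $n$, $\sup u$ and the distance to the boundary.

**(F2)** [C1, Bl, LM] If the origin is a free boundary point, then $u_r$ converges locally uniformly in $\mathbb R^{n+1}$ as $r\to0$. The limit is either $\frac12(x\cdot\nu)_+^2$ (a *regular* point) or a quadratic form $p(x)\ge0$ with $\Delta p=1$ (a *singular* point).

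**(F3)** [C1, KN] Near a regular point the free boundary is a $C^\infty$ hypersurface, and $u$ is $C^\infty$ up to it from the side $\{u>0\}$.

We also use the solvability of the obstacle problem in a cylinder [Fr] and standard linear parabolic theory [Li]. The latter includes the local maximum principle: $\sup_{Q_{1/2}}z\le C\big(\int_{Q_1}z^{1/4}\big)^4$ if $z\ge0$ is subcaloric, that is, $Hz\ge0$.

A continuous function $z\ge0$ that is subcaloric in $\{z>0\}$ is subcaloric. Hence $\partial_tu$ is subcaloric. So is $(u-\Psi)_+$ whenever $\Psi\ge0$ is continuous and $H\Psi\le1$. We call this *comparison*. It applies in particular when $\Psi$ is another solution.

**Lemma 1.** *Let $z\ge0$ be continuous on $\overline{Q_1}$, with $Hz\ge1$ in $\{z>0\}$ and $z(0,0)>0$. Then $\sup_{Q_\rho}z\ge\rho^2/(2n+1)$ for $\rho\le1$, and $\int_{Q_1}z^{1/4}\ge\varepsilon_0$ for some $\varepsilon_0=\varepsilon_0(n)>0$.*

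*Proof.* The function $\big(z-\frac{|x|^2-t}{2n+1}\big)_+$ is subcaloric and positive at the origin. So it is positive somewhere on the parabolic boundary of $Q_\rho$. This proves the first claim, and the local maximum principle gives the second. ∎

Call $v$ *admissible* if it is continuous and supercaloric in $\{u>0\}$ and has $\liminf v\ge0$ at every free boundary point. We set $v=0$ on $K$. Lemma 1 applied to $(u-v)_+$ gives
$$\int_{X+Q_1}(u-v)_+^{1/4}<\varepsilon_0\quad\Longrightarrow\quad v(X)\ge u(X).\tag{2}$$

We need (F3) with uniform constants. This form is standard, and the Appendix derives it from (F3).

**Lemma 2.** *There is $\varepsilon_1=\varepsilon_1(n)>0$ with the following property. Suppose that $U$ solves (1) in $Q_1^*$ and $|U-\frac12(x_n)_+^2|\le2\varepsilon_1$. Then in $Q_{1/2}^*$ we have $\{U>0\}=\{x_n>g(x',t)\}$ with $|g|\le\frac1{100}$. The derivatives of order $m$ of $g$, and of $U$ in $\{U>0\}$, are bounded there by $C(n,m)$.*

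## 3. The melting time is semiconcave

The conclusions of the Theorem are stable under countable unions, so we may work near one free boundary point. After translating and rescaling, this point is the origin and $u$ solves (1) near $\overline{Q_4^*}$. Constants may depend on $u$.

We shall twice use the following remark about a $C^2$ curve $\gamma$ in $\mathbb R^{n+1}$ with both endpoints in $K$:
$$\partial_{\gamma'\gamma'}u+\gamma''\cdot Du\ge0\ \text{ on }\gamma\cap\{u>0\}\quad\Longrightarrow\quad\gamma\subset K.\tag{3}$$
Indeed, on a component of $\{u\circ\gamma>0\}$ the function $u\circ\gamma$ would be convex and would vanish at both ends.

**Proposition 3.** *There are positive constants $L,C_0,\Lambda,\rho_0$ such that:*

(a) *In $Q_3^*$ we have $|\nabla u|\le L\,\partial_tu$ and $\{u>0\}=\{t>\tau(x)\}$, where $\tau$ is $L$-Lipschitz.*

(b) *In $Q_1^*\cap\{u>0\}$ we have $\partial_{\xi\xi}u\ge-C_0|\xi|^2\partial_tu$ for all $\xi\in\mathbb R^{n+1}$.*

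(c) *The function $\tau-\Lambda|x|^2$ is concave in $B_{\rho_0}$.*

*Proof.* Since $\partial_tu>0$ in $\{u>0\}$, dominated convergence gives $M$ with $\int_{Q_4^*}(u-M\partial_tu)_+^{1/4}<\varepsilon_0/2$.

(a) For small $\varepsilon>0$ and every unit $e\in\mathbb R^n$, (2) applies to $v=M\partial_tu+\varepsilon\partial_eu$ at each point of $Q_3^*$. This gives $|\nabla u|\le L\partial_tu$. Thus $u$ is nondecreasing in every direction $(\xi_x,\xi_t)$ with $\xi_t\ge L|\xi_x|$, and we can take
$$\tau(x)=\inf\{s+L|x-y|:(y,s)\in Q_3^*,\ u(y,s)>0\}.$$

(b) Let $|\xi|=1$ and $0<h<1$, and put
$$v_h(X)=h^{-2}\big(u(X+h\xi)+u(X-h\xi)-2u(X)\big).$$
This function is continuous, nonnegative on $K$, and supercaloric in $\{u>0\}$. So its restriction to $\{u>0\}$ is admissible.

Let $X=(x,t)\in Q_2^*$ with $d=t-\tau(x)>0$. By (a), $Du$ is bounded and caloric in a Euclidean ball of radius $2cd$ about $X$. Hence $|D^2u|\le Cd^{-2}$ in the ball of radius $cd$, and $|v_h(X)|\le Cd^{-2}$ if $h\le cd$. If $h>cd$, the same bound follows from $|v_h|\le C/h$.

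The function $(t-\tau(x))^{-1/2}$ is integrable on $Q_2^*\cap\{u>0\}$. So the integral of $|v_h|^{1/4}$ over this set is bounded independently of $h$ and $\xi$. By (2), $M\partial_tu+\varepsilon v_h\ge0$ in $Q_1^*$ for a fixed small $\varepsilon$. Let $h\to0$.

(c) Put $\Lambda=C_0(L+2)^2/2$ and take $\rho_0$ small. For $x_0,x_1\in B_{\rho_0}$, let $\rho=|x_1-x_0|$, $X_i=(x_i,\tau(x_i))\in K$, and
$$\gamma(s)=(1-s)X_0+sX_1-\big(0,\Lambda\rho^2s(1-s)\big),\qquad0\le s\le1 .$$
Then $|\gamma'|\le(L+2)\rho$ and $\gamma''=(0,2\Lambda\rho^2)$. By (b) and (3), $\gamma\subset K$. This means that
$$\tau((1-s)x_0+sx_1)\ge(1-s)\tau(x_0)+s\tau(x_1)-\Lambda s(1-s)\rho^2,$$
which is (c). ∎

## 4. Rectifiability and good points

Let $S=\{x\in B_{\rho_0}:(x,\tau(x))\in\Sigma\}$. From now on, $\Sigma$ denotes the graph of $\tau$ over $S$. We claim that
$$\tau(x)\le\tau(x_0)+\Lambda|x-x_0|^2\qquad\text{for }x_0\in S,\ x\in B_{\rho_0}.\tag{4}$$
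The function $\tau-\tau(x_0)-\Lambda|x-x_0|^2$ is concave and vanishes at $x_0$. If it were positive somewhere, it would be positive on a truncated open cone with vertex $x_0$. Then $u(\cdot,\tau(x_0))$ would vanish on that cone. The polynomial $p$ in (F2) would vanish on an open set, which is impossible.

By (4), $|\tau(x)-\tau(y)|\le\Lambda|x-y|^2$ for $x,y\in S$. Thus **the map $x\mapsto(x,\tau(x))$ from $S$ onto $\Sigma$ is Lipschitz for the parabolic distance.**

For $x\in S$, let $\operatorname{Tan}(x)$ be the compact set of all limits of $\pm(x_k-x)/|x_k-x|$, where $x_k\in S\setminus\{x\}$ and $x_k\to x$. The solution vanishes at $(x_k,\tau(x_k))$. Rescaling by $|x_k-x|$ therefore shows that
$$\operatorname{Tan}(x)\subset\{p=0\},\tag{5}$$
where $p$ is the blow-up at $(x,\tau(x))$. The next lemma is classical.

**Lemma 4.** *The set of $x\in S$ for which $\operatorname{Tan}(x)$ misses some $m$-dimensional linear subspace is a countable union of Lipschitz images of subsets of $\mathbb R^{n-m}$.*

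*Proof.* By compactness, the subspace $\Pi$ can be chosen from a fixed countable dense family. There is also an integer $j$ such that $\operatorname{dist}(y-x,\Pi)\ge|y-x|/j$ for all $y\in S\cap B_{1/j}(x)$. Group the points according to $(\Pi,j)$, and cut each group into pieces of diameter less than $1/j$. On each piece, the projection onto $\Pi^\perp$ has a Lipschitz inverse. ∎

By (5), Lemma 4 with $m=1$ applies to every point of $S$. **This proves part (1) of the Theorem.** If $n=1$, then $\Sigma$ is countable and we take $\Sigma^\infty=\Sigma$. Assume from now on that $n\ge2$.

Call $(x,\tau(x))\in\Sigma$ *good* if $\operatorname{Tan}(x)$ meets every two-dimensional subspace. Define
$$\Sigma^\infty=\{\text{good points}\}.$$
By Lemma 4 with $m=2$, **the set $\Sigma\setminus\Sigma^\infty$ is $(n-2)$-rectifiable.**

At a good point, (5) forces $p=p_\nu$ for some $\nu$. Moreover, $\operatorname{Tan}(x)$ contains every unit vector $e\perp\nu$, because it meets $\operatorname{span}(e,\nu)$ and lies in $\nu^\perp$.

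## 5. A second-derivative test

In §5–7 the origin is a good point. Until further notice $\nu=e_n$, so that $p=\frac12x_n^2$.

For a unit vector $e\in\mathbb R^n$, let $\mathcal A(e)$ be the set of $A=(A_x,A_t)\in\mathbb R^{n+1}$ such that, for some $\rho>0$,
$$\partial_{\xi\xi}u+A\cdot Du\ge0\quad\text{in }Q_\rho^*\cap\{u>0\},\quad\text{whenever }|\xi-(e,0)|<\rho .$$
By Proposition 3(b), $(0,a)\in\mathcal A(e)$ for large $a$.

**Lemma 5.** (a) *If $e\perp e_n$ and $A\in\mathcal A(e)$, then $A_t\ge0$.*

(b) *Let $r_k\to0$, $c_k>0$, $|e^k|=1$ and $A_k\in\mathbb R^{n+1}$. Define*
$$v_k(x,t)=c_k(\partial_{e^ke^k}u+A_k\cdot Du)(r_kx,r_k^2t)$$
*on $\{u_k>0\}$, and $v_k=0$ elsewhere. Suppose that $\liminf v_k>0$ a.e. in $Q_1$ and $\int_{Q_1}(v_k)_-^{1/4}\to0$. Then $A_k$ is an interior point of $\mathcal A(e^k)$ for large $k$.*

*Proof.* (a) Since $e\in\operatorname{Tan}(0)$, there are singular points $X_k=(x_k,t_k)\to0$ with $X_k/\ell_k\to\pm(e,0)$, where $\ell_k=|x_k|$. Consider the parabola
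$$\gamma(s)=sX_k/\ell_k-\tfrac12s(\ell_k-s)A,\qquad0\le s\le\ell_k .$$
It joins $0$ to $X_k$, it has $\gamma''=A$, and $\gamma'\to\pm(e,0)$ uniformly. By (3), $\gamma\subset K$ for large $k$.

Let $\gamma_t$ be its time component. Applying (4) at both endpoints gives $\gamma_t(s)\le Cs^2$ and $\gamma_t(s)\le t_k+C(\ell_k-s)^2$. Hence $\gamma_t'(0)\le0\le\gamma_t'(\ell_k)$, and so $A_t\ge0$.

(b) For large $k$ we have $u_k\le1$ in $Q_1$, and thus
$$(u_k-Mv_k)_+^{1/4}\le(1-M(v_k)_+)_+^{1/4}+M^{1/4}(v_k)_-^{1/4}.$$
By Fatou's lemma we can fix $M$ so that $\int_{Q_1}(u_k-Mv_k)_+^{1/4}<\varepsilon_0$ for all large $k$. Fix such a $k$.

Replace $((e^k,0),A_k)$ in the definition of $v_k$ by a nearby pair $(\xi,A)$. By Proposition 3(b) and (F1), the resulting functions are admissible for $u_k$ and uniformly bounded below. By dominated convergence, the strict inequality persists on $X+Q_1$ for all $(X,\xi,A)$ near $(0,(e^k,0),A_k)$. Now apply (2). ∎

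For example, $\partial_{nn}u_k$ is bounded and tends to $1$ off $\{x_n=0\}$. So (b), with $A_k=0$, gives
$$u\text{ is convex in }x_n\text{ near the origin.}\tag{6}$$

**Lemma 6.** *Let $r$ be small, $\nu$ any unit vector, $w=u_r-p_\nu$ and $N=\sup_{Q_2}|w|$. Then $|Dw|\le CN$ and $\partial_{\nu\nu}w\le CN$ in $Q_1$.*

*Proof.* The function $\partial_tw=\partial_tu_r\ge0$ is subcaloric, and its integral over $Q_2$ is at most $CN$. Hence $\partial_tw\le CN$ in $Q_{3/2}$.

For spatial directions, Proposition 3(b) is invariant under rescaling. It gives $\partial_{ee}w\ge-CN$ in $Q_{3/2}$ for unit $e\perp\nu$. Since $\Delta w\le\partial_tw$, we also get $\partial_{\nu\nu}w\le CN$. A bound on $|w|$ and a one-sided bound on its second derivative along a line bound its first derivative along that line. ∎

The same proof applies in translated and rescaled cylinders.

**Lemma 7.** *Let $r_k\to0$, $\nu_k\to e_n$ and $\delta_k>0$. Suppose that $q_k=(u_k-p_{\nu_k})/\delta_k$ is locally uniformly bounded in $\{t\le0\}$. Then a subsequence converges locally uniformly in $\{t\le0\}$ to a function $q$ that is caloric off $\{x_n=0\}$ and vanishes on $\{x_n=0\}$.*

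*Proof.* Lemma 6 gives the convergence and a local bound on $\partial_tq_k$. Compact subsets of $\{x_n\ne0\}$ eventually lie in $\{u_k>0\}$. On them $q_k$ is caloric and converges smoothly. Also $\partial_tq\ge0$, $q\ge0$ on $\{x_n=0\}$, and $q(0,t)=0$ because $u(0,t)=0$ for $t\le0$.

Suppose that $q(\ell e,t_1)>0$ for some unit $e\perp e_n$, $\ell>0$ and $t_1<0$. After multiplying $r_k$ by a constant, we may assume $t_1=-1$. Set
$$\mu=\inf\{a:(0,a)\in\mathcal A(e)\},\qquad v=\partial_{ee}q+\mu\,\partial_tq .$$
By Lemma 5(a), $\mu\ge0$. Since $\partial_tu\ge0$, we have $(0,a)\in\mathcal A(e)$ for every $a>\mu$. Use this with $\xi=(e^k,0)$, where $e^k\perp\nu_k$ and $e^k\to e$. Letting $k\to\infty$ and then $a\downarrow\mu$ shows that the caloric function $v$ is nonnegative in $\{x_n\ne0\}$.

Suppose that $v(\cdot,-1)$ vanished identically in one of the two half-spaces. Then $q(\cdot,-1)$ would be concave in the direction $e$ there. By continuity, $s\mapsto q(se,-1)$ would be concave on $\mathbb R$. This is impossible, because that function is nonnegative, zero at $0$ and positive at $\ell$. By the strong maximum principle, therefore, $v>0$ for $x_n\ne0$ and $t>-1$.

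Now put $v_k=\delta_k^{-1}(\partial_{ee}u_k+\mu\partial_tu_k)$. Since $\partial_{ee}p_{\nu_k}\ge0$, we have $\liminf v_k\ge v>0$ a.e. in $Q_1$. For each $a>\mu$ and large $k$, we have $v_k\ge-(a-\mu)\partial_tq_k$ in $Q_1$. So $(v_k)_-\to0$ uniformly. By Lemma 5(b), $(0,\mu)$ is an interior point of $\mathcal A(e)$. This contradicts the definition of $\mu$. ∎

## 6. An expansion with error $r^{7/2}$

In this section, $\bar r>0$ is small and fixed.

**Proposition 8.** *For $r\le\bar r$ we have $|u_r-p|+|\nabla(u_r-p)|\le Cr^{3/4}$ in $Q_1$. In particular, $\{u_r=0\}\cap Q_1\subset\{|x_n|\le Cr^{3/4}\}$.*

*Proof.* Let $\delta(r)=\min_\nu\sup_{Q_1^*}|u_r-p_\nu|$. By (F2), $\delta(r)\to0$, and we can choose minimizers $\nu(r)\to e_n$. For $r/2\le s\le r$,
$$\sup_{B_1}|p_{\nu(r)}-p_{\nu(s)}|\le4\delta(r)+\delta(s).\tag{7}$$
It suffices to prove $\delta(r)\le Cr^{3/4}$. Summing (7) over dyadic scales then bounds $u_r-p$, and Lemma 6 bounds its gradient. The last claim follows because $\nabla u=0$ on $K$.

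Suppose that $\delta(r)r^{-3/4}$ is unbounded, and let $r_k$ maximize it on $[1/k,\bar r]$. Then $r_k\to0$. Put $\delta_k=\delta(r_k)$, $\nu_k=\nu(r_k)$ and $q_k=(u_k-p_{\nu_k})/\delta_k$. By maximality and (7),
$$\sup_{Q_R^*}|q_k|\le CR^{11/4}\qquad\text{for }1\le R\le\bar r/r_k .$$
By Lemma 6, a subsequence converges locally uniformly in $\mathbb R^{n+1}$ to some $q$.

By Lemma 7, odd reflection and Liouville's theorem, $q=x_n(c_\pm+b_\pm\cdot x')$ in $\{\pm x_n>0,\ t\le0\}$. Thus $\partial_tq$ vanishes for $t<0$. It is nonnegative and subcaloric, and it has polynomial growth by Lemma 6. So it vanishes for all $t$.

By (4), $q$ is caloric in $\{t>\Lambda|x|^2\}$. Being independent of $t$, it is harmonic in $\mathbb R^n$. Hence $q=x_n(c+b\cdot x')$. Since $q_k$ and $\nabla q_k$ vanish at the origin, Lemma 6 gives $q_k(s\nu_k,0)\le Cs^2$ for $|s|<1$. Therefore $c=0$.

Let $\tilde\nu_k$ be the unit vector in the direction of $\nu_k+\delta_k(b,0)$. Then $p_{\tilde\nu_k}=p_{\nu_k}+\delta_kq+o(\delta_k)$ in $B_1$. Thus $\sup_{Q_1^*}|u_k-p_{\tilde\nu_k}|=o(\delta_k)$, contrary to the definition of $\delta_k$. ∎

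Let $\mathcal P$ be the finite-dimensional space of functions
$$P=|x_n|\big(at+\beta(x')+cx_n^2\big)+x_n\big(\tilde at+\tilde\beta(x')+\tilde cx_n^2\big),$$
where $\beta,\tilde\beta$ are quadratic forms, $6c=a-\Delta\beta$ and $6\tilde c=\tilde a-\Delta\tilde\beta$. These are exactly the functions that vanish on $\{x_n=0\}$ and are, on each side of it, parabolically $3$-homogeneous caloric polynomials.

**Proposition 9.** *Let $E(r)=\min_{P\in\mathcal P}\sup_{Q_1}|r^{-1}(u_r-p)-P|$. Then $E(r)\le Cr^{1/2}$ for $r\le\bar r$. In particular,*
$$u\le Cr^{7/2}\quad\text{on }Q_r\cap\{x_n=0\}.\tag{8}$$

*Proof.* Suppose that $E(\rho_k)\rho_k^{-1/2}\to\infty$. Let $\omega(s)=\max(s^{1/2},s^{-1/2})$, and note that $\omega(ss')\le\omega(s)\omega(s')$. By Proposition 8, $E(r)\le Cr^{-1/4}$. So $E(r)/\omega(r/\rho_k)$ attains its maximum on $(0,\bar r]$ at some $r_k$. Then
$$E(r)\le E(r_k)\,\omega(r/r_k)\ \text{ for all }r\le\bar r,\qquad E(r_k)r_k^{-1/2}\ge E(\rho_k)\rho_k^{-1/2}\to\infty .$$
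In particular $r_k\to0$. Put $\epsilon_k=r_kE(r_k)$ and $\eta_k=r_k^{3/4}$, so that
$$\eta_k^2=o(\epsilon_k).\tag{9}$$

Write $u_k=p+P_k+\epsilon_kW_k$, where $P_k/r_k$ is a minimizer for $E(r_k)$. Minimizers at comparable scales $r,s$ differ by at most $C(E(r)+E(s))$. Summing over dyadic scales, upwards and downwards from $r_k$, gives
$$\sup_{Q_R}|W_k|\le CR^3\omega(R)\ \text{ for }0<R\le\bar r/r_k,\qquad\min_{P\in\mathcal P}\sup_{Q_1}|W_k-P|=1.\tag{10}$$

By Proposition 8, the coefficients $a_k,\beta_k,\dots$ of $P_k$ are $O(\eta_k)$. On each fixed cylinder we also have $\partial_nu_k=x_n+O(\eta_k)$ and $\{u_k=0\}\subset\{|x_n|\le C\eta_k\}$. Outside this strip, $W_k$ is caloric.

Steps 1–3 show that, along a subsequence,
$$W_k\to0\quad\text{locally uniformly on }\{x_n=0,\ t\le0\}.\tag{11}$$

*Step 1: $\beta_k(x')\le C\epsilon_k|x'|^2$.* Otherwise, along a subsequence, there are unit vectors $e^k\perp e_n$ such that $b_k=\beta_k(e^k)$ satisfies $b_k/\epsilon_k\to+\infty$. Put
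$$v_k=b_k^{-1}\big(\partial_{e^ke^k}u_k-2\tilde\beta_k(e^k)\,\partial_nu_k\big).$$
We claim that
$$b_k\big|v_k-2|x_n|\big|\le C\epsilon_k/x_n^2\quad\text{a.e. in }Q_1 .$$
Where $|x_n|\ge2C\eta_k$, this follows from (9) and the interior estimate $|\nabla^2W_k|\le C/x_n^2$. In the remaining strip, the left side is bounded by (F1), while $\epsilon_k/x_n^2\to\infty$ uniformly by (9).

Thus $v_k\to2|x_n|$ a.e. Since $|x_n|^{-1/2}$ is integrable, also $\int_{Q_1}(v_k)_-^{1/4}\to0$. By Lemma 5(b), $\mathcal A(e^k)$ has an interior point with zero time component. This contradicts Lemma 5(a).

*Step 2: $a_k$ controls $P_k$.* Evaluate the inequalities $\partial_tu_k\ge0$ and $\partial_{ee}u_k\ge-C_0\partial_tu_k$ at the points $(\pm e_n,0)$, where the derivatives of $W_k$ are bounded. For unit $e\perp e_n$, we get
$$a_k\ge|\tilde a_k|-C\epsilon_k,\qquad\beta_k(e)\ge|\tilde\beta_k(e)|-C(|a_k|+\epsilon_k).$$
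Together with Step 1, this shows that all coefficients of $P_k$ are $O(|a_k|+\epsilon_k)$.

If $a_k/\epsilon_k$ has a bounded subsequence, then Lemma 7 applies to $(u_k-p)/\epsilon_k$ and gives (11). So we may assume $a_k/\epsilon_k\to+\infty$.

*Step 3: a barrier.* Fix $R>0$ and $\sigma\in(0,1)$. For $|y'|\le R$, consider the cylinder $Z=\{|x'-y'|<1,\ |x_n|<1,\ -1<t\le0\}$. Choose $N=N(R)$ with $|W_k|\le N$ and $\beta_k\le N\epsilon_k$ on $Z$. Define
$$\Phi=|x'-y'|^2-t-nx_n^2-|x_n|+(n+2)\sqrt{x_n^2+2(t+\sigma)_+}\,,$$
$$\Psi=p+P_k+N\epsilon_k\Phi+C_1\eta_k^2 .$$

In $Z$ we have $\Phi\ge|x'-y'|^2-t+|x_n|$. So $\Phi\ge0$, and $\Phi\ge1$ on the parabolic boundary, where therefore $u_k\le\Psi$. Since $|P_k|\le C\eta_k|x_n|$, we have $\Psi\ge0$ for a suitable $C_1=C_1(R)$.

Off $\{x_n=0\}$, the square root is supercaloric and the rest of $\Phi$ has $H=-1$. Thus $H\Psi\le1$ there. The part of $H\Psi$ carried by $\{x_n=0\}$ has density
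$$2\big(a_kt+\beta_k(x')-N\epsilon_k+(n+2)N\epsilon_k\chi_{\{t<-\sigma\}}\big).$$
This is nonpositive for large $k$, because $a_k/\epsilon_k\to\infty$. By comparison, $u_k\le\Psi$ in $Z$.

On the hyperplane, $W_k=u_k/\epsilon_k$ is nonnegative and nondecreasing in $t$. Hence
$$0\le W_k(y',0,t)\le W_k(y',0,0)\le(n+2)N\sqrt{2\sigma}+C_1\eta_k^2/\epsilon_k .$$
Since $\sigma$ is arbitrary, (11) follows from (9).

*Step 4: conclusion.* In either half-cylinder $Q_R\cap\{\pm x_n>0\}$, let $h_k$ be the caloric function with boundary values $W_k(x,t)-W_k(x',0,t)$. There
$$0\ge H(W_k-h_k)\ge-\epsilon_k^{-1}\chi_{\{|x_n|\le C\eta_k\}}.$$
Comparing with a function of $x_n$ alone, and using (11) and (9), we get
$$0\le W_k-h_k\le o(1)+C\eta_k^2/\epsilon_k\to0 .$$

The odd extensions of the $h_k$ are bounded and caloric. So a subsequence of $W_k$ converges, locally uniformly in $\{t\le0\}$, to a function $W$ that vanishes on $\{x_n=0\}$ and is caloric off it.

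By (10), $\sup_{Q_R}|W|\le C\max(R^{7/2},R^{5/2})$ for all $R>0$. Liouville's theorem shows that $W$ is a polynomial of parabolic degree at most $3$ on each side. The bound for small $R$ excludes terms of lower degree. Thus $W\in\mathcal P$, contradicting the second part of (10). ∎

## 7. Expansions of all orders

We first show that the ice separates the water until just before time $0$. Let $u^\pm=u\,\chi_{\{\pm\partial_\nu u>0\}}$, where for now still $\nu=e_n$.

**Lemma 10.** *For small $r$, the functions $u^\pm$ solve (1) in $B_{2r}\times(-4r^2,-r^{9/4}]$, and $u=u^++u^-$ there.*

*Proof.* Put $\rho=Mr^{7/6}$, with $M$ large and fixed. We claim that every ball $B_\rho(y)$, with $y=(y',0)$ and $|y'|\le3r$, contains a point where $\tau\ge-2\rho^2$.

Otherwise $\partial_tu$ is positive and caloric in $B_\rho(y)\times(-2\rho^2,0]$. At the point $(y+\frac\rho2e_n,-\frac32\rho^2)$, Propositions 3(a) and 8 give
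$$L\,\partial_tu\ge|\nabla u|\ge\rho/2-Cr^{7/4}\ge\rho/4 .$$
By Harnack's inequality, $\partial_tu(y,t)\ge c\rho$ for $-\rho^2\le t\le0$. Thus $u(y,0)\ge cM^3r^{7/2}$. For large $M$ this contradicts (8), and the claim follows.

Given $|x'|\le2r$, apply the claim with $y'=x'+2\rho\sigma$ for each $\sigma\in\{-1,1\}^{n-1}$. We obtain points $z_\sigma$ such that one of the vectors $z_\sigma'-x'$ lies in each open orthant. Their convex hull therefore contains a point $z=(x',z_n)$, with $|z_n|\le\rho$. By semiconcavity, $\tau(z)\ge-C\rho^2>-r^{9/4}$ for small $r$.

So at the times in question, each vertical line over $B_{2r}'$ meets $K$ at height at most $\rho$. By (6), $\partial_nu\ne0$ wherever $u>0$ in our cylinder. Thus $\{u>0\}$ is the disjoint union of the open sets $\{\pm\partial_nu>0\}$. Since $u$ and $Du$ vanish on their boundaries, the functions $u^\pm$ are $C^1$, are $C^{1,1}$ in $x$, and solve (1). ∎

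To compare different good points, we now allow any orthonormal coordinates with $|\nu-e_n|\le\varepsilon_1$. By Proposition 8 there is a dyadic number $r_0\le3200^{-4}$ such that, for all $r\le r_0$, Lemma 10 holds and
$$|u^\pm-\tfrac12(x_n)_\pm^2|\le2\varepsilon_1r^2\quad\text{in }Q_r.\tag{12}$$

Let $R_s=B_s'\times(-s^2,-s^2/2)$. For a formal power series $J$ in $(x',t)$, let $J_m$ be its part of ordinary degree at most $m$.

**Proposition 11.** *There are formal power series $J^\pm$ with the following property. For $s\le r_0/20$ and $(x',t)\in R_s$, the set $\{x_n\in(-s,s):u(x',x_n,t)=0\}$ is a nonempty interval $[g^-,g^+]\subset(-s/2,s/2)$, and*
$$|g^\pm(x',t)-J_m^\pm(x',t)|\le C_ms^{m+1}\qquad\text{for every }m .$$
*The constants $C_m$ and the coefficients of $J_m^\pm$ are bounded in terms of $n$, $m$ and $r_0$ only.*

*Proof.* For dyadic $r\le r_0$, let $U_r\ge0$ solve $HU_r=\chi_{\{U_r>0\}}$ in $Q_r^*$, with data
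$$u^+\big(x,\min(t,-r^{9/4})\big)$$
on the parabolic boundary. By comparison, $U_r=u^+$ for $t\le-r^{9/4}$, $\partial_tU_r\ge0$, and $U_r$ satisfies the bound (12) in $Q_r^*$.

Moreover, $\partial_tU_r>0$ in $\{U_r>0\}$. Otherwise, by the strong maximum principle, some $U_r(x,\cdot)$ would be a positive constant on an initial time interval, contrary to (1) for $u$.

So Lemma 2 applies, and $\{U_r>0\}=\{x_n>g_r(x',t)\}$ in $Q_{r/2}^*$. Here $|g_r|\le r/100$, and $r^{-1}g_r(rx',r^2t)$ has $C^m$ norm at most $C(n,m)$.

Write $O(r^\infty)$ for a quantity bounded by $C(n,j)r^j$ for every $j$. In $Q_{r/2}$, the function $|U_r-U_{r/2}|$ is subcaloric, is at most $r^2$, and vanishes for $t\le-r^{9/4}$. Given $y\in B_{r/4}$, compare it on $B_{r/4}(y)\times(-r^{9/4},0]$ with the caloric function
$$2r^2\exp\Big(\lambda^2(t+r^{9/4})-\frac{\lambda r}{4\sqrt n}\Big)\sum_{i=1}^n\cosh\lambda(x_i-y_i),\qquad\lambda=r^{-9/8}.$$
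This gives
$$\sup_{Q_{r/4}}|U_r-U_{r/2}|\le C\exp(-cr^{-1/8})=O(r^\infty).$$

Suppose that $g_r$ and $g_{r/2}$ differ by $d$ at a point of $Q'_{r/10}=B'_{r/10}\times(-r^2/100,0]$. By the bounds on their first derivatives, one solution vanishes on a backward cylinder of radius $cd$ centred at a free boundary point of the other. By Lemma 1, the other solution reaches $c'd^2$ on that cylinder. Hence $d=O(r^\infty)$.

After rescaling, the interpolation inequality $\|f\|_{C^m}\le C\|f\|_\infty^{1/2}\|f\|_{C^{2m}}^{1/2}$ now gives, for each $m$,
$$\|g_r-g_{r/2}\|_{C^m(Q'_{r/10})}=O(r^\infty).\tag{13}$$

The cylinders are nested. Summing (13) over the scales larger than $r$ gives $\|g_r\|_{C^m(Q'_{r/10})}\le C(n,m,r_0)$. Summing over the smaller scales shows that each Taylor coefficient of $g_r$ at the origin converges, with error $O(r^\infty)$. Let $J^+$ be the limiting series. By Taylor's theorem,
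$$|g_r-J_m^+|\le C(n,m,r_0)\,r^{m+1}\quad\text{in }Q'_{r/10}.$$
Write $g_r^+=g_r$. The same construction for $u^-$ gives $g_r^-$ and $J^-$.

Given $s$, choose a dyadic $r$ with $r/40<s\le r/20$. On $R_s$ we have $t<-r^{9/4}$. So, for $|x_n|<s$, the set $\{u>0\}$ over $R_s$ is the disjoint union of $\{x_n>g_r^+\}$ and $\{x_n<g_r^-\}$. Thus $g^\pm=g_r^\pm$ have the stated properties. ∎

*Remark.* The same summation applies to $U_r(x',g_r(x',t)+y,t)$ for $0\le y\le r/10$. It shows that $u$ itself has an expansion to every order on each side of the ice in these regions. We do not need this.

## 8. End of the proof

Finitely many coordinate systems suffice to have $|\nu-e_n|\le\varepsilon_1$ at every good point. So $\Sigma^\infty$ is a countable union of sets $\Gamma$, as small as we like, on each of which the coordinates and $r_0$ are fixed. It suffices to treat one such $\Gamma$.

For $X=(x,t_X)\in\Gamma$, write $X'=(x',t_X)$. Let $J_X^\pm$ be the series of Proposition 11, translated back to $X$. They are centred at $X'$, and their constant term is $x_n$.

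**Whitney extension.** Let $X,Y\in\Gamma$ and $\rho=|x-y|$, so that $|t_X-t_Y|\le\Lambda\rho^2$. Take $s=M\rho$, with $M\ge4$ and $M^2\ge8\Lambda$. Both $X'+R_s$ and $Y'+R_s$ contain
$$Y'+B'_{s/2}\times(-\tfrac78s^2,-\tfrac58s^2).$$
Over this set, the intervals $[g^-,g^+]$ attached to $X$ and to $Y$ coincide, since each lies in the range of heights used to define the other. Hence $J^\pm_{X,2m}-J^\pm_{Y,2m}=O(\rho^{2m+1})$ there.

By scaling and the equivalence of norms on polynomials, the derivatives of order $j\le m$ of this difference at $Y'$ are $O(\rho^{2m+1-2j})$. Dropping the terms of degree above $m$, we obtain
$$|D^j(J^\pm_{X,m}-J^\pm_{Y,m})(Y')|\le C_m\,\rho^{m+1-j},\qquad0\le j\le m.\tag{14}$$

The case $m=1$, $j=0$ gives $|x_n-y_n|\le C|X'-Y'|+C\rho^2$. As $\Gamma$ is small, it follows that $\rho\le C|X'-Y'|$. So (14) is Whitney's compatibility condition on $\{X':X\in\Gamma\}$. It is uniform, and so it passes to the closure. Whitney's theorem [W] gives $G^\pm\in C^\infty(\mathbb R^n)$ whose Taylor series at $X'$ is $J_X^\pm$, for every $X\in\Gamma$.

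**The manifolds.** Let $h=G^+-G^-$ and $X\in\Gamma$. Then $G^\pm(X')=x_n$, so $h(X')=0$. On $X'+R_s$ we have
$$0\le g^+-g^-=h+O(s^3).$$
Letting $s\to0$ gives $\nabla_{x'}h(X')=0$.

Next, for $t<t_X$ we have $u(x,t)=0$, so $g^-(x',t)\le x_n\le g^+(x',t)$. Also $\tau(x',g^\pm(x',t))=t$, and $\tau$ is $L$-Lipschitz. Hence $(g^+-g^-)(x',t)\ge2(t_X-t)/L$, and so $\partial_th(X')\le-2/L$.

By the implicit function theorem, $\{h=0\}$ is a smooth graph $t=\varphi(z')$ near $X'$. Therefore, near $X$, the set $\Gamma$ lies in the smooth $(n-1)$-dimensional manifold
$$\big\{\big(z',\,G^+(z',\varphi(z')),\,\varphi(z')\big)\big\}.$$

Since $\nabla_{x'}h(Y')=0$ for all $Y\in\Gamma$, the times of these points of $\Gamma$ are critical values of $\varphi$. The critical values of a $C^k$ function on an open subset of $\mathbb R^{d}$ form an $\mathcal H^{d/k}$-null set [Fe, 3.4.3]. As $\varphi$ is $C^\infty$, we get $\dim_{\mathcal H}\pi_t(\Gamma)=0$. Together with §4, **this proves part (2).**

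**Singular times.** By part (2), $\pi_t(\Sigma\setminus\Sigma^\infty)$ is a countable union of sets $f(F)$, where $F\subset\mathbb R^{n-2}$ is bounded and $|f(a)-f(b)|\le C|a-b|^2$. Such a set has Hausdorff dimension at most $(n-2)/2$. This settles $n=2$ and $n=3$.

If $n=4$, the $C^{1,1}$ form of Whitney's theorem [St, Ch. VI] extends $f$ to a $C^{1,1}$ function on $\mathbb R^2$ whose gradient vanishes on $F$. The critical values of such a function have measure zero [Ba]. **This proves part (3).** ∎

## Appendix. Proof of Lemma 2

Fix a small $\delta=\delta(n)$ and then take $\varepsilon_1$ much smaller. We shrink the cylinder slightly at each step.

By Lemma 1, $U=0$ for $x_n\le-\delta$. Clearly $U>0$ for $x_n\ge\delta$. As $\varepsilon_1\to0$, the derivatives $DU$ and $\nabla^2U$ remain bounded by (F1). Off $\{x_n=0\}$, they converge to those of $\frac12(x_n)_+^2$.

Let $\xi\in\mathbb R^{n+1}$ be a unit vector orthogonal to $(e_n,0)$, and let $v=\partial_nU\pm\delta^{-1}\partial_\xi U$. Then $(U-v)_+\to0$ boundedly a.e., so a rescaled form of (2) gives $v\ge U$. Hence the free boundary is a $\delta$-Lipschitz graph $x_n=g(x',t)$ with $|g|\le\delta$. All its points are regular by (F2). By (F3), $g$ is smooth and $U$ is smooth up to the graph. It remains to bound their derivatives.

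On the graph, $\nabla^2U=\nu\otimes\nu$, where the spatial unit normal satisfies $|\nu-e_n|\le C\delta$. So $(|\nabla^2U-e_n\otimes e_n|-C\delta)_+$, extended by zero to $\{U=0\}$, is subcaloric. It is small in $L^1$, and thus $|\nabla^2U-e_n\otimes e_n|\le C'\delta$ in $\{U>0\}$.

Following [KN], set $y=(x',\partial_nU)$ and $V(y,t)=x_ny_n-U$. Then $V$ is defined in a half-cylinder $\{y_n\ge0\}$, vanishes on $\{y_n=0\}$, and satisfies
$$g=\partial_nV|_{y_n=0},\qquad\partial_tV=\Delta'V+1-\frac{1+|\nabla'\partial_nV|^2}{\partial_{nn}V},\qquad|\nabla^2V-e_n\otimes e_n|\le C\delta .$$

Each $\partial_\xi V$ is bounded and vanishes on $\{y_n=0\}$. It solves a linear equation in nondivergence form whose coefficients are $C\delta$-close to those of the heat equation. The $W^{2,1}_q$ estimates, with a fixed $q>n+2$, bound $\partial_\xi V$ and $\nabla\partial_\xi V$ in a Hölder norm. The equation then gives the same bound for $\partial_{nn}V$.

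Repeating this argument with Schauder estimates bounds the derivatives of $V$ of each order $m$ by $C(n,m)$. The same bounds follow for $g$ and $U$. ∎

## References

[Ba] S. M. Bates, *Toward a precise smoothness hypothesis in Sard's theorem*, Proc. Amer. Math. Soc. 117 (1993).

[Bl] A. Blanchet, *On the singular set of the parabolic obstacle problem*, J. Differential Equations 231 (2006).

[C1] L. Caffarelli, *The regularity of free boundaries in higher dimensions*, Acta Math. 139 (1977).

[C2] L. Caffarelli, *Some aspects of the one-phase Stefan problem*, Indiana Univ. Math. J. 27 (1978).

[CF] L. Caffarelli, A. Friedman, *Continuity of the temperature in the Stefan problem*, Indiana Univ. Math. J. 28 (1979).

[CCT] M. Carducci, R. Colombo, C. Torres-Latorre, *The singular set in the thin Stefan problem*, arXiv:2610.10751.

[Co] G. Colombo, *Generic regularity in time for solutions of the Stefan problem in 4+1 dimensions*, arXiv:2504.11876.

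[D] *Dimension of the singular set in the parabolic obstacle problem*, arXiv:2603.06352.

[Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[FRS] A. Figalli, X. Ros-Oton, J. Serra, *The singular set in the Stefan problem*, J. Amer. Math. Soc. 37 (2024); arXiv:2103.13379.

[FS] A. Figalli, J. Serra, *On the fine structure of the free boundary for the classical obstacle problem*, Invent. Math. 215 (2019).

[Fr] A. Friedman, *Variational Principles and Free-Boundary Problems*, Wiley, 1982.

[KN] D. Kinderlehrer, L. Nirenberg, *Regularity in free boundary problems*, Ann. Scuola Norm. Sup. Pisa 4 (1977); *The smoothness of the free boundary in the one phase Stefan problem*, Comm. Pure Appl. Math. 31 (1978).

[Li] G. Lieberman, *Second Order Parabolic Differential Equations*, World Scientific, 1996.

[LM] E. Lindgren, R. Monneau, *Pointwise regularity of the free boundary for the parabolic obstacle problem*, Calc. Var. Partial Differential Equations 54 (2015).

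[SY] O. Savin, H. Yu, *Regularity of the singular set in the fully nonlinear obstacle problem*, J. Eur. Math. Soc. 25 (2023).

[St] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton University Press, 1970.

[W] H. Whitney, *Analytic extensions of differentiable functions defined in closed sets*, Trans. Amer. Math. Soc. 36 (1934).
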